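# Global weak solutions through contact, and finite-time touchdown, for a three-dimensional fluid–plate system with Navier slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a three-dimensional incompressible viscous fluid between a rigid wall and an undamped elastic plate. With Navier slip, we show that a smooth solution with smooth forces can touch the wall in finite time. We also show that weak solutions exist for all time, through contact, for all finite-energy data. The method gives global existence without slip as well.

## 1. Introduction

### 1.1 The problem

Let $\omega=(\mathbb R/2\pi\mathbb Z)^2$ and $\mathbb H=\omega\times(0,\infty)$, with points $(x,z)$ and vectors $v=(v',v_3)$. The fluid occupies $\Omega_h=\{0<z<h(t,x)\}$. Put
$$N=(-\nabla h,1),\quad J=|N|,\quad v^0=v|_{z=0},\quad v^h=v|_{z=h},\quad \Sigma=2Du-pI,$$
where $Du$ is the symmetric gradient. With friction coefficients $\beta_0,\beta_1$, the system is
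$$
\begin{aligned}
&u_t+u\cdot\nabla u=\operatorname{div}\Sigma+f,\qquad \operatorname{div}u=0\quad\text{in }\Omega_h,\\
&h_{tt}+\Delta^2h=g-\Sigma^hN\cdot e_3,\\
&u^h\cdot N=h_t,\qquad \big(\Sigma^hN+\beta_1J(u^h-h_te_3)\big)\times N=0,\\
&u_3^0=0,\qquad(\Sigma^0e_3)'=\beta_0(u^0)'.
\end{aligned}\tag{1}
$$
We call $\{h>0\}$ the *wet set* and $\{h=0\}$ the *contact set*.

### 1.2 Previous results

Mîndrilă and Roy [MR] construct three-dimensional weak solutions with slip, for a cylindrical Koiter shell, up to the first contact. They describe the evolution after contact as "widely open". The slip theories [MC, CKS] also stop at contact. We ask whether contact occurs and whether solutions continue past it. We work in the flat geometry in which these questions are usually posed. The best results I know are the following.

* **Contact with slip.** A rigid sphere reaches a wall in finite time [GHW]. Tawri and Ward [TW] prove contact in two dimensions, for a damped beam, with stress $\mu\nabla u-pI$ and prescribed pressures and outflow.
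* **No slip, two dimensions.** Contact does not occur for strong solutions, with damping [GH] or without it [Li]. Weak solutions exist globally regardless of contact [CGH].
* **No slip, three dimensions.** Weak solutions exist up to contact [CDEG, G, LR]. Contact is excluded under extra regularity assumptions [BKLM1], or if the energy is small compared with the squared mean height [BKLM2].
* **Compressible fluids.** Global solutions allowing contact, with a defect measure, are constructed for bulk solids in [KMT].

### 1.3 Weak solutions

For $\Psi$ with values in $\mathbb R^2$, put $\mathcal C\Psi=(\partial_z\Psi,-\operatorname{div}_x\Psi)$. A *test field* is a divergence-free $\phi\in C_c^\infty([0,\infty)\times\overline{\mathbb H})$ with $\phi_3^0=0$. It equals $\mathcal C\Psi$ for $\Psi=\int_0^z\phi'$.

A test field is *admissible for $h$* if $\phi'=V(t,x)$ near the graph of $h$, for some smooth $V$. Near the graph we then have $\Psi=zV+Q(t,x)$, where $Q$ is smooth and vanishes near the contact set. The associated plate test function is
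$$\xi=\phi^h\cdot N=-\operatorname{div}(hV+Q).$$
The field $V$ is arbitrary. In particular, it need not vanish on the contact set. Define
$$\mathcal P(h,\xi)=\iint\Big[\Delta h\,(\Delta\xi+V\!\cdot\!\nabla\Delta h)-h_t(\xi_t+V\!\cdot\!\nabla h_t)+\tfrac12(|\Delta h|^2-h_t^2)\operatorname{div}V\Big].$$
For smooth $h$ this equals $\iint(\Delta h\Delta\xi-h_t\xi_t)$. The highest derivatives cancel inside the first two parentheses, so $\mathcal P$ is defined at finite energy. Expanding gives
$$\mathcal P(h,\xi)=-\iint\mathsf T(h):\nabla V+\mathcal P_1,\qquad \mathsf T(h)=\tfrac12(|\Delta h|^2-h_t^2)I+2\Delta h\,\nabla^2h.\tag{2}$$
The integrand of $\mathcal P_1$ is linear in $(h_t,\Delta h)$, with coefficients affine in $(h,\nabla h)$.

The energy and dissipation are
$$E=\tfrac12\int_{\Omega_h}|u|^2+\tfrac12\int_\omega(h_t^2+|\Delta h|^2),\qquad
\mathcal D=\int_{\Omega_h}2Du:\nabla u+\int_\omega\big(\beta_0|u^0|^2+\beta_1J|u^h-h_te_3|^2\big).$$
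Let $E_0$ be the energy of the data $(u_{\rm in},h_0,h_1)$. Write $\hat v(x,y)=v(x,yh(x))$ for $0<y<1$.

**Definition.** A *global weak solution* satisfies the following for every $T<\infty$.

1. We have $0\le h\in L^\infty(0,T;H^2)$ and $h(0)=h_0$. Also $h_t,\ u1_{\Omega_h}\in L^\infty(0,T;L^2)$ and $Du\in L^2_{t,x,z}$. Locally over the wet set, $\hat u\in L^2_tW^{1,19/10}$ up to $y=0,1$.
2. The wall velocities $u^0,u^h\in L^2((0,T)\times\omega)$ are the traces of $u$ on the wet set, and they coincide on the contact set. We have $\operatorname{div}u=0$, $u_3^0=0$ and $u^h\cdot N=h_t$. Moreover $h_t+\operatorname{div}\int_0^hu'\,dz=0$ in distributions on all of $(0,\infty)\times\omega$.
3. There are matrix-valued measures $M_t$ supported in $\{h(t)=0\}$ such that, for every admissible test field,
$$
\begin{aligned}
&\iint_{\Omega_h}\big[-u\cdot\phi_t+(2Du-u\otimes u):\nabla\phi-f\cdot\phi\big]+\mathcal P(h,\xi)\\
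&\quad+\iint_\omega\big[\beta_0u^0\cdot\phi^0+\beta_1J(u^h-h_te_3)\cdot(\phi^h-\xi e_3)-g\xi\big]\\
&=\int_{\Omega_{h_0}}u_{\rm in}\cdot\phi(0)+\int_\omega h_1\xi(0)+\iint\nabla V:dM_t\,dt.
\end{aligned}\tag{3}
$$
4. For almost every $t$,
$$E(t)+\tfrac16|M_t|(\omega)+\int_0^t\mathcal D\le E_0+\int_0^t\Big(\int_{\Omega_h}f\cdot u+\int_\omega gh_t\Big).\tag{4}$$

The *contact stress* $M$ is absent on the wet set, and hence before the first contact. There (3) is a weak form of the whole system (1), including both slip laws.

Testing across the contact set is a real restriction. Take $f=g=0$, $u=0$ and $h=(1-|x|^2)_+^2$. This artificially pinned blister solves (1) on the wet set, with $p=64$. But (4) forces $M=0$ and $u^0=u^h=0$. Choosing $Q=0$ and $V=\zeta(t)x$ near the unit disc then gives $\mathcal P=-3\iint\zeta|\Delta h|^2$, which violates (3).

### 1.4 Results

Assume
$$0\le h_0\in H^2(\omega),\quad h_1\in L^2(\omega),\quad u_{\rm in}\in L^2(\Omega_{h_0}),\quad (f,g)\in L^2_{\rm loc}([0,\infty);L^2(\mathbb H)\times L^2(\omega)).$$
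The initial velocities enter only through (3) and (4), so the usual compatibility conditions are not needed.

**Theorem 1 (existence through contact).** *Let $0\le\beta_0<\infty$ and $0<\beta_1<\infty$. For all such data there is a global weak solution. Given $\gamma>0$, it can be chosen with $\int_0^\infty|M_t|(\omega)\,dt\le\gamma$.*

For the no-slip problem, require $u^0=0$, $u^h=h_te_3$ and $\nabla u\in L^2$. Use only test fields with $\phi^0=0$ and $V=0$, and delete $M$ and the friction terms. As is customary without slip, replace $2Du$ by $\nabla u$.

**Theorem 2 (no slip).** *For all such data the no-slip problem has a global weak solution. If $\log h_0\in L^1$, then $\sup_{t\le T}\|\log h(t)\|_{L^1}<\infty$ for every $T$. In that case the contact set has zero area at every time.*

**Theorem 3 (contact occurs).** *Let $0\le\beta_0,\beta_1<\infty$. There are $T>0$, forces $f\in C_c^\infty([0,\infty)\times\overline{\mathbb H})$ and $g\in C^\infty([0,\infty)\times\omega)$, and a smooth solution of (1) on $[0,T)$ with $h>0$, such that as $t\uparrow T$:*

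* *$h=(1+o(1))\big(e^{-1/(T-t)}+|x|^2\big)$ uniformly for $|x|^2\le\frac12$;*
* *$h(t)\to h_*$ in $C^3$, where $h_*$ is smooth and vanishes only at $x=0$;*
* *$\|u(t)\|_\infty\to0$, while $\|\nabla u(t)\|_\infty\ge(1-o(1))(T-t)^{-2}$.*

*Both $f$ and $g-\Delta^2h_*$ vanish for $t\ge T$, and $\Delta^2h_*=0$ near the contact point.*

To my knowledge, Theorem 1 is the first continuation past contact for an incompressible fluid and an elastic structure with slip. Theorem 2 gives global existence without the dimensional restriction of [CGH] or the size condition of [BKLM2]. Theorem 3 appears to be the first contact result for such a system in three dimensions, and the first for an undamped structure.

I do not prove uniqueness, or that $M$ can be taken to be exactly zero. The forces in Theorem 3 are constructed together with the solution, and no stability of the contact is claimed.

The main difficulty in Theorem 1 is that $\Omega_h$ is not Lipschitz and degenerates at contact. With slip, the velocity also jumps across the plate, so the extension used in [CGH] is unavailable. We use instead that $\|\nabla^2h\|_{L^2}$ is invariant under dilations of three-dimensional space.

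## 2. Estimates that are uniform up to contact

In this section $h\ge0$ and $\|h\|_{H^2}\le R$. Constants may depend on $R$, but never on $\min h$.

**Lemma 4.** *There are $C_0,c>0$ such that*
$$h(x)\le C_0\big(h(y)+|x-y|\big).\tag{5}$$
*If $\ell=ch(x_0)>0$, then $h(x_0)/2\le h\le2h(x_0)$ on $B(x_0,2\ell)$. Moreover $k=h(x_0+\ell\,\cdot)/\ell$ satisfies $k\ge1$ on $B_2$ and $\|k\|_{H^2(B_2)}\le C$.*

*Proof.* For $\ell$ in any bounded range, the rescaled function satisfies $\|\nabla^2k\|_{L^2(B_2)}\le C$. So there is an affine $a$ with $\|k-a\|_{H^2}+\|k-a\|_\infty\le C$. Since $k\ge0$, we have $a\ge-C$ on $B_2$, and hence $|\nabla a|\le C(1+k(0))$. Thus
$$\|k\|_{H^2(B_2)}\le C(1+h(x_0)/\ell).$$
Taking $x_0=y$ and $\ell=|x-y|$ gives (5). Taking $\ell=h(x_0)$ and using $H^2\subset C^{1/2}$ gives the comparability, for some $c\le\frac12$. Finally take $\ell=ch(x_0)$. ∎

Let $\mathbb V$ be the closure in $H^1(\mathbb H)$ of the divergence-free fields in $C_c^\infty(\overline{\mathbb H})$ that are tangent to the wall. Put
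$$[v]^2=\int_{\Omega_h}|Dv|^2+\int_\omega|v^h|^2.$$

**Lemma 5.** *If $h>0$ and $v\in\mathbb V$, then*
$$\int_{\Omega_h}\frac{|v|^2}{h}+\int_\omega\frac{|v^h-v^0|^2}{h}\le C[v]^2,\tag{6}$$
$$\|\hat v\|_{W^{1,19/10}(B(x_0,c\lambda)\times(0,1))}\le C_\lambda[v]\qquad\text{whenever }h(x_0)\ge\lambda.\tag{7}$$

We will use that $W^{1,19/10}$ of a three-dimensional cylinder embeds compactly in $L^4$, and that its trace map into $L^3$ is compact. For Korn inequalities with loss away from contact, see [Le]. The harmonic splitting below is due to Kondratiev and Oleinik [KO].

*Proof.* Rescale as in Lemma 4. Let $O=\{x\in B_2,\ 0<z<k(x)\}$ and $e=\|Dv\|_{L^2(O)}$.

A rigid motion tangent to $\{z=0\}$ is horizontal and independent of $z$. By Korn's inequality on $B_2\times(0,1)$, there is such a motion $\varrho$ with $\|v-\varrho\|_{H^1(B_2\times(0,1))}\le Ce$.

Solve $\Delta a=2\operatorname{div}Dv$ in $H_0^1(O)$, so that $\|\nabla a\|_2\le2e$. Since $\operatorname{div}v=0$, the field $w=v-\varrho-a$ is harmonic. Its second derivatives are linear combinations of first derivatives of $Dw$. Caccioppoli's inequality for $Dw$ therefore gives
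$$\|d\,\nabla^2w\|_{L^2(O)}\le Ce,\qquad d=\operatorname{dist}(\cdot,\partial O).$$

Set $m(x)=1+\sup_{y\in B_2}|k(x)-k(y)|/|x-y|$, and extend $k$ to $H^2(\mathbb R^2)$. Morrey's inequality bounds $(m-1)^3$ by a constant times the maximal function of $|\nabla k|^3$. Hence $\|m\|_{L^q(B_1)}\le C_q$ for all $q<\infty$.

For $x\in B_1$ and $z\ge\frac12$ we have $d\ge(k-z)/(Cm)$. On each vertical line apply Hardy's inequality
$$\int_{1/2}^kF^2\,dz\le C\int_{1/2}^k(k-z)^2F_z^2\,dz+C\int_{1/2}^1F^2\,dz$$
to $F=\nabla w$. This gives $\|m^{-1}\nabla(v-\varrho)\|_{L^2(O\cap\{x\in B_1\})}\le Ce$. Flattening costs a factor $1+|\nabla k|$, which is bounded in every $L^q$. By the Hölder and Poincaré inequalities,
$$\|\hat v-\varrho\|_{W^{1,19/10}(B_1\times(0,1))}\le Ce.$$
Since $\varrho$ is independent of $z$ and lies in a finite-dimensional space, taking traces yields
$$\|v^k-v^0\|_{L^2(B_1)}\le Ce,\qquad\|\hat v\|_{W^{1,19/10}}\le C\big(e+\|v^k\|_{L^2(B_1)}\big).$$

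Scaling back proves (7). It also bounds the left side of (6) over $B(x_0,ch(x_0))$ by the right side over $B(x_0,2ch(x_0))$. Multiply this local inequality by $h(x_0)^{-2}$ and integrate in $x_0$. Since $h$ is comparable to $h(x_0)$ on these discs, Fubini's theorem gives (6). ∎

Next we approximate $v$ by fields on which neither friction nor contact acts. Fix $\sigma\in(0,1)$. Since $\int_0ds/s=\infty$, there are $\lambda>0$ and a Lipschitz function $0\le\vartheta\le1$ with
$$\vartheta=0\text{ on }[0,\lambda],\qquad\vartheta=1\text{ on }[\sigma^2/C_0,\infty),\qquad s|\vartheta'(s)|\le\sigma/C_0.$$
The function $\tilde h(x)=\min_y(h(y)+|x-y|)$ is 1-Lipschitz, and $\tilde h\le h\le C_0\tilde h$ by (5). So $\zeta_h=\vartheta(\tilde h)$ satisfies
$$\zeta_h=0\text{ where }h\le\lambda,\qquad\zeta_h=1\text{ where }h\ge\sigma^2,\qquad h|\nabla\zeta_h|\le\sigma.\tag{8}$$
It depends continuously on $h$ in the uniform norm.

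Let $\mathcal A_\kappa(h)$ consist of the smooth $\Psi(x,z)$ with $\Psi=0$ for $z\le\kappa$ and $\partial_z\Psi=0$ for $z\ge h-\kappa$. Near and above the plate, $\mathcal C\Psi$ then has the form $\xi_\Psi(x)e_3$.

**Lemma 6.** *There are $\kappa,C_\sigma>0$, depending only on $\sigma$ and $R$, with the following property. For every $h>0$ and $v\in\mathbb V$, some $\Psi\in\mathcal A_\kappa(h)$ satisfies $\|\Psi\|_{C^2}\le C_\sigma[v]$ and*
$$\|\mathcal C\Psi-v\|_{L^2(\Omega_h)}+\|\xi_\Psi-\zeta_h\,v^h\cdot N\|_{L^2(\omega)}\le C\sigma[v],$$
*where $C$ is independent of $\sigma$.*

*Proof.* Normalize $[v]=1$, and put $\Theta=\int_0^zv'1_{\Omega_h}$ on $\omega\times\mathbb R$. The field $\bar v=\mathcal C\Theta$ equals $0$ below the wall, $v$ in $\Omega_h$, and $(v^h\cdot N)e_3$ above the plate. We have
$$\mathcal C(\zeta_h\Theta)=\zeta_h\bar v-(\nabla\zeta_h\cdot\Theta)e_3.$$
By (8), the square of the last term is at most $\sigma^2h^{-1}\int_0^h|v|^2dz$. By (6), that term is $O(\sigma)$ in $L^2_{\rm loc}$, and also $\|(1-\zeta_h)v\|_{L^2(\Omega_h)}\le C\sigma$.

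The set of all the fields $\zeta_h\bar v$ is precompact in $L^2_{\rm loc}$. Indeed, any sequence has a subsequence along which $h_n$ converges in $W^{1,6}$ and $\zeta_{h_n}$ converges uniformly. Over the set where $\lim h_n\ge\lambda/2$, (7) lets us assume that $\hat v_n$ converges in $L^2$ and $v_n^{h_n}$ converges in $L^3$. Then $\zeta_{h_n}\bar v_n$ converges in $L^2_{\rm loc}$.

For $0<\tau<1$ consider
$$(\zeta_h\Theta)\big(x,\tfrac\lambda2+(1+\tau)(z-\tfrac\lambda2)\big).$$
It vanishes for $z\le\tau\lambda/4$ and is independent of $z$ for $z\ge h-\tau\lambda/4$. The heights are equicontinuous. So mollification at a radius at most $\tau$, depending only on $\tau,\lambda,R$, produces $\Psi\in\mathcal A_{\tau\lambda/8}(h)$ with a uniform $C^2$ bound.

We have $\mathcal C\Psi=K_\tau\mathcal C(\zeta_h\Theta)$. Here $K_\tau$ consists of the dilation, multiplication of the horizontal components by $1+\tau$, and the mollification. These operators are uniformly bounded on $L^2_{\rm loc}$ and tend strongly to the identity, hence uniformly on compact sets. So a single choice of $\tau$ gives $\mathcal C\Psi-\zeta_h\bar v=O(\sigma)$ in $L^2$ of a fixed slab reaching one unit above all the plates. Restricting to $\Omega_h$ and to the top unit layer gives the two estimates. ∎

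## 3. The approximate problem

We make the plate slightly permeable, add a repulsive force, and extend the velocity to $\mathbb H$. For $0<\varepsilon<1$ define the leak $r=h_t-u^h\cdot N$. The plate equation is
$$h_{tt}+\Delta^2h=g+\varepsilon^2h^{-3}-r/\varepsilon+\beta_1J(u_3^h-h_t),\qquad h(0)=h_0+\sqrt\varepsilon,\quad h_t(0)=h_1.\tag{9}$$
The fluid equation is required for *all* test fields:
$$
\begin{aligned}
&\iint_{\Omega_h}\big[-u\cdot\phi_t+(2Du-u\otimes u):\nabla\phi-f\cdot\phi\big]+\varepsilon\int(u,\phi)_{H^1(\mathbb H)}\,dt\\
&+\iint_\omega\Big[\beta_0u^0\cdot\phi^0+\Big(\beta_1J(u^h-h_te_3)-\frac r\varepsilon N-\frac r2u^h\Big)\cdot\phi^h\Big]=\int_{\Omega_{h_0}}u_{\rm in}\cdot\phi(0).
\end{aligned}\tag{10}
$$
For Theorem 2, take $\beta_0=\beta_1=1/\varepsilon$ and replace $2Du$ by $\nabla u$. Sections 3 and 4 apply to both cases.

**Proposition 7.** *There is a global solution of (9)–(10) with $h>0$ and $u\in L^2_{\rm loc}([0,\infty);\mathbb V)$ such that, for almost every $t$,*
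$$E(t)+\int_0^t\Big(\mathcal D+\varepsilon\|u\|_{H^1}^2+\frac{\|r\|_2^2}\varepsilon\Big)\le E_0+C\varepsilon+\int_0^t\Big(\int_{\Omega_h}f\cdot u+\int_\omega gh_t\Big).\tag{11}$$

*Proof.* **Galerkin system.** Choose linearly independent fields $\phi_j$ among those defining $\mathbb V$, so that each such field is a $C^1$ limit, with uniformly bounded supports, of combinations of the $\phi_j$. Seek $u_n\in\operatorname{span}(\phi_1,\dots,\phi_n)$ and a trigonometric polynomial $h_n$ of degree at most $n$. Project (9) and its data. In the differential form of (10), use the momenta
$$\int_{\Omega_{h_n}}u_n\cdot\phi_j+\frac1n\int_{\mathbb H}u_n\cdot\phi_j,\qquad j\le n,\tag{12}$$
with initial values $\int_{\Omega_{h_0}}u_{\rm in}\cdot\phi_j$. The mass matrix is positive definite, so this ODE is locally solvable while $h_n>0$. For large $n$ we have $h_n(0)\ge h_0+\sqrt\varepsilon/2$. In particular the initial kinetic energy of the fluid is at most $\frac12\|u_{\rm in}\|_2^2$.

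Test with $(u_n,\partial_th_n)$. The time derivative produces the extra boundary term $\frac12\int h_t|u^h|^2$. The convective term gives $-\frac12\int(u^h\cdot N)|u^h|^2$. Their sum cancels $-\frac12\int r|u^h|^2$. We obtain (11), with $\frac1{2n}\|u_n\|_2^2+\frac{\varepsilon^2}2\int h_n^{-2}$ added to the energy.

By Gronwall's inequality all these terms are bounded on $[0,T]$. By (5),
$$\int h_n^{-2}\ge C^{-1}\log(1/\min h_n)-C.$$
Hence $h_n\ge c_{\varepsilon,T}>0$, and the ODE solution is global.

**The limit $n\to\infty$.** Along a diagonal subsequence, $h_n\to h$ in $C([0,T];W^{1,q})$ for all $q<\infty$, and $u_n\rightharpoonup u$ in $L^2(0,T;\mathbb V)$.

By Rellich's theorem, the functionals $u_n1_{\Omega_{h_n}}(t)$ lie in a fixed compact subset of $\mathbb V^*$. Each momentum (12) is bounded in $W^{1,1}(0,T)$, and its second term is $O(n^{-1/2})$. Therefore $u_n1_{\Omega_{h_n}}\to u1_{\Omega_h}$ in $L^2(0,T;\mathbb V^*)$. Pairing with $u_n$ gives convergence of the $L^2$ norms, and so strong convergence in $L^2$.

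The trace $v^h$ differs from $\tau^{-1}\int_{h-\tau}^hv\,dz$ by at most $\sqrt\tau\|\partial_zv\|_2$ in $L^2(\omega)$. Hence $u_n^{h_n}\to u^h$ strongly in $L^2$, and $r_n\rightharpoonup r$ in $L^2$. All terms in (9)–(10) now pass to the limit, and (11) follows by lower semicontinuity. ∎

Denote this solution by $(u_\varepsilon,h_\varepsilon)$, and write $\Omega_\varepsilon=\Omega_{h_\varepsilon}$. Let $\phi$ be admissible for $h_\varepsilon$, and let $\xi_\varepsilon=-\operatorname{div}(h_\varepsilon V+Q)$.

The right side $F$ of (9) lies in $L^2_tL^{4/3}_x$. Mollify (9) in $x$, test with $-\operatorname{div}(kV+Q)$, where $k$ is the mollified height, and remove the mollification using (2). This gives
$$\mathcal P(h_\varepsilon,\xi_\varepsilon)=\iint F\xi_\varepsilon+\int h_1\xi_\varepsilon(0).$$
On adding (10), the terms containing $r/\varepsilon$ cancel. Thus **$(u_\varepsilon,h_\varepsilon)$ satisfies (3), with the $M$ term replaced by**
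$$\mathcal R_\varepsilon=-\varepsilon\int(u_\varepsilon,\phi)_{H^1}\,dt+\iint_\omega\Big(\tfrac12r_\varepsilon\,u_\varepsilon^{h_\varepsilon}\cdot\phi^{h_\varepsilon}+\varepsilon^2h_\varepsilon^{-3}\xi_\varepsilon\Big).\tag{13}$$

Finally, integrating (9) and using (11) gives $\varepsilon^2\int_0^T\!\int h_\varepsilon^{-3}\le C\varepsilon^{-1/2}$. By Hölder's inequality,
$$\varepsilon^2\int_0^T\!\!\int h_\varepsilon^{-2}\le C\varepsilon^{1/3}.\tag{14}$$

## 4. Compactness

By (11), $E_\varepsilon$ is bounded in $L^\infty(0,T)$, $[u_\varepsilon]$ is bounded in $L^2(0,T)$, and $r_\varepsilon\to0$ in $L^2$. Along a subsequence, for all $T,q<\infty$,
$$h_\varepsilon\to h\ \text{ in }C([0,T];W^{1,q}),\qquad U_\varepsilon:=(u_\varepsilon1_{\Omega_\varepsilon},\partial_th_\varepsilon)\overset{*}{\rightharpoonup}U:=(u1_{\Omega_h},h_t)\ \text{ in }L^\infty(0,T;\mathcal H).$$
Here $\mathcal H=L^2(\omega\times(0,z_*))\times L^2(\omega)$, and $z_*$ exceeds all heights on $[0,T]$.

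**Proposition 8.** *We have $u_\varepsilon1_{\Omega_\varepsilon}\to u1_{\Omega_h}$ in $L^2((0,T)\times\mathbb H)$. Moreover $\partial_th_\varepsilon\to h_t$ and $\Delta h_\varepsilon\to\Delta h$ in $L^2_{\rm loc}$ of the wet set.*

*Proof.* **Velocities.** Fix $\sigma$ and take $\kappa$ from Lemma 6. Divide $[0,T]$ into finitely many intervals $I_j\ni t_j$ on which $\|h_\varepsilon(t)-h(t_j)\|_\infty\le\kappa/4$ for small $\varepsilon$. For $t\in I_j$,
$$\mathcal A_\kappa(h_\varepsilon(t))\subset\mathcal A^j:=\mathcal A_{\kappa/2}(h(t_j))\subset\mathcal A_{\kappa/4}(h_\varepsilon(t)).$$

Fix $\Psi\in\mathcal A^j$, cut it off above $z_*$, and test with $\mathcal C\Psi$ times a function of time supported in $I_j$. The friction terms vanish, and $\xi_\Psi=0$ where $h_\varepsilon<\kappa/2$. By (3) and (13), the function $\langle U_\varepsilon,(\mathcal C\Psi,\xi_\Psi)\rangle$ is bounded in $W^{1,1}(I_j)$. It therefore converges in $L^2(I_j)$. Since the $C^2$ unit ball is precompact in $C^1$,
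$$\mu_\varepsilon(t):=\sup\big\{|\langle U_\varepsilon-U,(\mathcal C\Psi,\xi_\Psi)\rangle|:\Psi\in\mathcal A^j,\ \|\Psi\|_{C^2}\le1\big\}\to0\quad\text{in }L^2(I_j).$$

Apply Lemma 6 to $u_\varepsilon(t)$. For almost every $t$,
$$\big|\langle U_\varepsilon-U,(u_\varepsilon1_{\Omega_\varepsilon},\zeta_{h_\varepsilon}\partial_th_\varepsilon)\rangle\big|\le\Big(C\sigma+C_\sigma\mu_\varepsilon+C_\sigma|\Omega_h\setminus\Omega_\varepsilon|^{1/2}\Big)[u_\varepsilon]+C\|r_\varepsilon\|_2.$$
Integrate in time. Using the weak convergence of $U_\varepsilon$ and the uniform convergence $\zeta_{h_\varepsilon}\to\zeta_h$, we get
$$\limsup_{\varepsilon\to0}\Big(\iint|u_\varepsilon1_{\Omega_\varepsilon}-u1_{\Omega_h}|^2+\iint\zeta_h|\partial_th_\varepsilon-h_t|^2\Big)\le C\sigma.$$
Since $\sigma$ is arbitrary and $\zeta_h=1$ on $\{h\ge\sigma^2\}$, both claims about the velocities follow.

**Bending.** Let $\zeta(t,x)\ge0$ be smooth, with compact support in $\{h>0,\ t>0\}$. Let $w$ be $h_\varepsilon-h$ minus its spatial mean, and put
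$$Q=-\zeta\nabla\Delta^{-1}w,\qquad\xi=-\operatorname{div}Q,\qquad\phi=\mathcal C(\chi(z)Q).$$
Here $\chi\in C_c^\infty(0,\infty)$ equals one near all values taken by $h$ on $\operatorname{supp}\zeta$. Mollifying $Q$ justifies this test, which has $V=0$ and no friction terms.

As $\varepsilon\to0$, we have $\phi\to0$ in $L^\infty_t(H^1\cap L^\infty)$, while $\phi_t,\xi_t\rightharpoonup0$ in $L^2$. The inertial terms tend to zero by the strong convergence just proved. The convective term tends to zero because (7) bounds $u_\varepsilon$ in $L^2_tL^4$ over $\operatorname{supp}\zeta$. The viscous terms, the forces and $\mathcal R_\varepsilon$ also tend to zero.

Hence $\iint\Delta h_\varepsilon\Delta\xi\to0$. Since $\Delta\xi-\zeta\Delta w\to0$ in $L^2$ and $\Delta w\rightharpoonup0$, we conclude that $\iint\zeta|\Delta w|^2\to0$. ∎

## 5. Proofs of Theorems 1 and 2

**Kinematics.** Since $h_\varepsilon\to h$ uniformly, $1_{\Omega_\varepsilon}Du_\varepsilon\rightharpoonup1_{\Omega_h}Du$. By (6), both traces are bounded in $L^2$. Let $u^0,u^h$ be their weak limits. By (7) these are the traces of $u$ on the wet set, and by (6) they agree on the contact set. Passing to the limit in
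$$\partial_th_\varepsilon-r_\varepsilon=u_\varepsilon^{h_\varepsilon}\cdot N_\varepsilon=-\operatorname{div}\int_0^{h_\varepsilon}u_\varepsilon'\,dz$$
completes conditions 1 and 2 of the definition.

**Contact stress and energy.** Put $w=h_\varepsilon-h$. Since $\|\nabla^2w\|_2=\|\Delta w\|_2$,
$$\int_\omega|\mathsf T(w)|\le3\int_\omega(w_t^2+|\Delta w|^2).$$
Along a subsequence, $\mathsf T(w)\overset{*}{\rightharpoonup}M_t\,dt$. By Proposition 8, this measure is supported in the contact set. For $0\le\zeta\in C_c(0,\infty)$,
$$\int\zeta E_\varepsilon\,dt=\int\zeta E\,dt+\tfrac12\iint\zeta\,(w_t^2+|\Delta w|^2)+o(1).$$
So (11) and lower semicontinuity give (4).

**Momentum.** A field admissible for $h$ is admissible for $h_\varepsilon$ when $\varepsilon$ is small, with the same $V$ and $Q$. Since $\mathsf T$ is quadratic, (2) gives
$$\mathcal P(h_\varepsilon,\xi_\varepsilon)\to\mathcal P(h,\xi)-\iint\nabla V:dM_t\,dt.$$
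The fluid terms converge by Proposition 8. The friction terms converge because
$$J_\varepsilon(\phi^{h_\varepsilon}-\xi_\varepsilon e_3)=J_\varepsilon\,(V,V\cdot\nabla h_\varepsilon)$$
converges strongly in $L^2$. The first two terms of (13) are $O(\sqrt\varepsilon)$. The third equals
$$-\tfrac32\varepsilon^2\iint h_\varepsilon^{-2}\operatorname{div}V-\varepsilon^2\iint h_\varepsilon^{-3}\operatorname{div}Q.$$
It tends to zero by (14), and because $Q$ vanishes near the contact set. This proves (3).

**Making $M$ small.** We use a restarting device from the theory of dissipative Euler flows; compare [FJL].

Let $s$ be a Lebesgue point of $U$ at which (4) holds. Cutting off the test field in time gives (3) on $[0,s]$, with the end term $\int u(s)\cdot\phi(s)+\int h_t(s)\xi(s)$. So we may continue from $s$ with a new solution having data $(u(s),h(s),h_t(s))$. The result is a weak solution, and after time $s$ its energy inequality has slack at least $m(s)/6$, where $m(t)=|M_t|(\omega)$.

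Put $b(t)=\frac\gamma2e^{-t}$ and $s_0=0$. At step $j\ge1$, stop if $m\le b$ almost everywhere after $s_{j-1}$. Otherwise restart at a time $s_j$ as above with $m(s_j)>b(s_j)$. Choose it so close to the essential infimum of such times that
$$\int_{s_{j-1}}^{s_j}(m-b)_+\le2^{-j-1}\gamma.$$
The energy inequality gives $\sum_{s_j\le T}b(s_j)\le C_T$, so the restart times cannot accumulate. The resulting global solution has $\int_0^\infty m\le\gamma$. Theorem 1 is proved. ∎

**No slip.** In this case (11) gives $u^0=0$, $u^h=h_te_3$ and $\nabla u\in L^2$. Neither friction nor $M$ acts on the permitted test fields. So the same limit gives a global weak solution.

The flux $q=\int_0^hu'\,dz$ satisfies $|q|\le h^{3/2}\|\partial_zu\|_{L^2(0,h)}$. Put $k=h+\tau$ with $\tau>0$. Since $h_t=-\operatorname{div}q$,
$$\Big|\frac d{dt}\int\log k\Big|=\Big|\int\frac{q\cdot\nabla k}{k^2}\Big|\le\|\nabla u\|_2\Big(\int\frac{|\nabla k|^2}k\Big)^{1/2}.$$
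A standard integration by parts (Bernis; Lions–Villani) gives
$$\int\frac{|\nabla k|^4}{k^2}=\int\frac{\operatorname{div}(|\nabla k|^2\nabla k)}k\le4\int\frac{|\nabla k|^2}k|\nabla^2k|.$$
Thus $\int|\nabla k|^4/k^2\le16\|\nabla^2h\|_2^2$, and $|\frac d{dt}\int\log k|\le C_T\|\nabla u\|_2$ uniformly in $\tau$. Integrate in time and let $\tau\downarrow0$. Since $h$ is bounded above, Theorem 2 follows. ∎

## 6. Proof of Theorem 3

We solve the unforced equations to infinite order at the contact point, and take the remainders as the forces. The leading velocity is the plug flow of lubrication theory with slip; compare [GHW]. Here the deformation of the plate must also be determined.

### 6.1 Function classes

Shift time so that $t\uparrow0$, and put
$$L=1/|t|,\qquad\delta=e^{-L},\qquad\rho=|x|^2,\qquad\lambda=\delta+\rho.$$
Consider smooth functions of $(t,\rho,z)$ on $\{0\le\rho\le1,\ 0\le z\le2\lambda\}$, defined for $t<0$ near $0$. Write $b\in S^m$ if for all $i,j,l$ there is $C$ such that
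$$|\partial_t^i\partial_\rho^j\partial_z^lb|\le L^C\lambda^{m-j-l}\qquad\text{for $t$ near }0.$$
Set $X^m=\delta S^m\subset S^{m+1}$ and $X^\infty=\bigcap_mX^m$. All derivatives of a function in $X^\infty$ tend uniformly to zero as $t\uparrow0$.

We have $\delta,\rho,z\in S^1$ and $S^mS^n\subset S^{m+n}$. In both scales, $\partial_t$ preserves the order, $\partial_\rho$ and $\partial_z$ lower it by one, and $\int_0^z$ raises it by one. We need three more facts.

**(a) Radial integration.** For functions of $(t,\rho)$, put $Ab=\int_0^1b(t,s\rho)\,ds$. Then $A$ preserves $X^m$ for $m\ge-1$, because
$$\int_0^1s^j(\delta+s\rho)^{m-j}ds\le\lambda^{m+1-j}\int_0^1\frac{ds}{\delta+s\rho}\le CL\lambda^{m-j}.$$
So, for $m\ge-1$, both $\int_0^\rho=\rho A$ and $\mathcal I=\frac14\int_0^\rho A$ map $X^m$ to $X^{m+1}$. The operator $\mathcal I$ is a right inverse of $\Delta=4\partial_\rho\rho\partial_\rho$. Also $\int_\rho^1$ maps $X^{-2}$ to $X^{-1}$.

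**(b) Evaluation on the plate.** Let $h=\lambda+\eta$ with $\eta(t,\rho)\in X^1$. Then $h/\lambda\to1$ uniformly, $1/h\in S^{-1}$, and $b\mapsto b^h$ preserves each class. If $\eta$ changes by an element of $X^{k+1}$, $k\ge0$, then for $b\in X^m$ the function $b^h$ changes by an element of $X^{m+k+1}$. These statements follow from the chain rule and the mean value formula in $z$.

**(c) Borel summation.** If $b_n\in S^n$, there is $b$ with $b-\sum_{n<k}b_n\in S^k$ for every $k$.

To prove this, fix a smooth $0\le\chi\le1$ equal to one on $[0,\frac12]$ and to zero on $[\frac34,\infty)$. Put
$$\tilde b_n=\chi(|t|/t_n)\,\chi(\lambda L^{m_n})\,b_n.$$
Near $t=0$, we have $\lambda\ge L^{-m_n}/2$ on the support of $\tilde b_n-b_n$. So this difference lies in every $S^k$. A time derivative of the cutoffs costs a constant times $L^2$, and a $\rho$ derivative costs a constant times $1/\lambda$. These constants do not depend on $t_n$. Since $\lambda\le L^{-m_n}$ on the support of $\tilde b_n$, we can choose $m_n$ large and then $t_n\le2^{-n}$ small so that
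$$|\partial_t^i\partial_\rho^j\partial_z^l\tilde b_n|\le2^{-n}\lambda^{n-1-j-l}\qquad(i+j+l\le n).$$
Take $b=\sum\tilde b_n$.

### 6.2 The axisymmetric equations

The unknown is $Y=(a,\theta,\pi,\eta)\in\mathcal Y^0$, where only $\theta$ depends on $z$ and
$$\mathcal Y^k=X^{k-1}\times X^{k-1}\times X^{k-1}\times X^{k+1}.$$
Set
$$h=\lambda+\eta,\quad v=a+\int_0^z\theta,\quad\psi=\int_0^zv,\quad w=-2(\rho\psi)_\rho,\quad u=(xv,w).$$
Then $\operatorname{div}u=0$ and $u_3^0=0$. Also $v\in X^{-1}$ and $\psi,w,h_t\in X^0$.

Direct computation gives $u_t+u\cdot\nabla u-\Delta u=(x(R-\theta_z),Z)$, where
$$
\begin{aligned}
R&=v_t+v^2+2\rho vv_\rho+w\theta-4\rho v_{\rho\rho}-8v_\rho\in X^{-2},\\
Z&=w_t+2\rho vw_\rho+ww_z-4\rho w_{\rho\rho}-4w_\rho+2(\rho\theta)_\rho\in X^{-1}.
\end{aligned}
$$
The quadratic terms of $R$ lie in $X^{-1}$, and $v_z=\theta\in X^{-1}$. Therefore
$$G:=R_z-2Z_\rho\in X^{-2}.$$
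Take $p=\pi-\int_0^zZ$. The fluid force is then $(xF,0)$, where
$$F_z=G-\theta_{zz},\qquad F^0=(R-\theta_z)^0+2\pi_\rho.\tag{15}$$

The kinematic condition is $h_t=-2(\rho\psi^h)_\rho$, or equivalently
$$\psi^h=ah+\int_0^h(h-z)\theta\,dz=-\tfrac12Ah_t.\tag{16}$$
The slip law at the wall is
$$\theta^0=\beta_0a.\tag{17}$$

On the plate $J^2=1+4\rho h_\rho^2$. Given (16), the relative velocity there is $v$ times the tangent vector $(x,2\rho h_\rho)$. Pairing the slip law with this vector gives
$$\Big[(1-4\rho h_\rho^2)(\theta+2w_\rho)+4h_\rho(w_z-v-2\rho v_\rho)+\beta_1J^3v\Big]^h=0.\tag{18}$$
The azimuthal component vanishes by symmetry. Write the left side of (18) as $\theta^h-B$. Then $B\in X^{-1}$, and $\theta$ enters $B$ only through $v$, $w$ and $\rho\theta$.

Finally, since $\Delta^2\lambda=0$, the load is
$$g=\Delta^2\eta-\Pi,\qquad\Pi=\big[p-2w_z+2\rho h_\rho(\theta+2w_\rho)\big]^h-h_{tt}\in X^{-1}.\tag{19}$$

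### 6.3 Solution to infinite order

Define $\Phi Y=(a^+,\theta^+,\pi^+,\eta^+)$ by the following four steps. Each step uses the components already updated.
$$
\begin{aligned}
a^+&=-\frac1h\Big(\tfrac12Ah_t+\int_0^h(h-z)\theta\,dz\Big),\\
\theta^+&=\beta_0a^++K+\frac zh\big(B-\beta_0a^+-K^h\big),\qquad K=\int_0^z(z-s)G\,ds,\\
\pi^+&=\tfrac12\int_\rho^1R_*-\tfrac12\int_0^\rho\big((R-\theta_z)^0-R_*\big),\\
\eta^+&=\mathcal I^2\Pi.
\end{aligned}
$$
Here $R_*\in X^{-2}$ is fixed. It is the value of $(R-\theta_z)^0$ after applying the first two steps to $Y=0$. By (15)–(19), a fixed point of $\Phi$ would solve (1) for $\rho\le1$ with $f=g=0$.

**Claim.** *The map $\Phi$ preserves $\mathcal Y^0$. If $Y$ changes by an element of $\mathcal Y^k$, $k\ge0$, then $\Phi Y$ changes by an element of $\mathcal Y^{k+1}$.*

We check the four steps in order.

1. We have $a^+\in X^{-1}$. The functions $h_t$ and $\int_0^h(h-z)\theta\,dz$ change in $X^{k+1}$, and $1/h$ changes in $S^k$. So $a^+$ changes in $X^k$.
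2. After this update, $v$ changes in $X^k$ and $w$ in $X^{k+1}$. Also $\rho\theta$ changes in $X^k$, while $h_\rho$ and $J$ change in $S^{k+1}$. By (b), $B$ changes in $X^k$. The function $G$ changes in $X^{k-2}$, so $K$ changes in $X^k$. Hence $\theta^+\in X^{-1}$ changes in $X^k$.
3. Now $(R-\theta_z)^0$ changes in $X^{k-1}$. The case $k=0$ shows that $(R-\theta_z)^0-R_*\in X^{-1}$. By (a), $\pi^+\in X^{-1}$, and it changes in $X^k$.
4. With the first three components updated, $\Pi\in X^{-1}$ changes in $X^k$. By (a), $\eta^+\in X^1$, and it changes in $X^{k+2}$.

This proves the claim.

The iterates $Y_n=\Phi^n(0)$ therefore satisfy $Y_{n+1}-Y_n\in\mathcal Y^n$. By (c), there is $Y$ with $Y-Y_n\in\mathcal Y^n$ for all $n$. By the claim, $\Phi Y-Y$ lies in every $\mathcal Y^n$. For this $Y$, the functions $F$ and $g$ and the errors in (16)–(18) all belong to $X^\infty$.

### 6.4 An exact solution on the torus

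With $\chi$ as in (c), let $h_*(\rho)=\int_0^\rho\chi$. Replace $\psi$, $p$ and $h$ by
$$\chi(\rho)\psi,\qquad\chi(\rho)p,\qquad h_*+\partial_\rho\big(\rho\chi(\rho)A(\delta+\eta)\big).$$
Nothing changes for $\rho\le\frac12$. For $\rho\ge\frac34$ the fluid is at rest and $h$ is constant, so the fields extend to $\omega$. On $\rho\ge\frac12$ all the classes $X^m$ coincide. Thus the errors in (16)–(18) remain in $X^\infty$, and they vanish for $\rho\ge\frac34$.

We remove these errors by three successive additions to $\psi$, with coefficients depending on $(t,\rho)$.

* Adding $c_1z^2$ changes $\theta^0-\beta_0a$ by $2c_1$. This corrects (17).
* Adding $c_2z^3$ preserves (17) and changes $\psi^h$ by $c_2h^3$. This corrects (16).
* Adding $c_3z^3(z-h)^2$ preserves both. It changes the left side of (18) by
$$2c_3h^3\big[(1-4\rho h_\rho^2)^2+16\rho h_\rho^2\big]=2c_3h^3J^4.$$
This corrects (18).

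The required $c_i$ lie in $X^\infty$ and vanish for $\rho\ge\frac34$. Incompressibility and all the boundary conditions now hold exactly.

Define $f$ and $g$ by the first two lines of (1). Then $f=(xF,F_3)$, where $F$, $F_3$ and $g-\Delta^2h_*$ belong to $X^\infty$ and vanish for $\rho\ge\frac34$.

Choose $T$ so small that everything is defined and $0<h\le\frac54\lambda$ on $[-T,0)$ for $\rho\le1$. Extend $f$ to $\mathbb H$ by multiplying it by a smooth function of $z/\lambda$ that equals one below $\frac32$ and zero above $\frac74$. All derivatives of $f$ and $g-\Delta^2h_*$ tend uniformly to zero as $t\uparrow0$. So both extend smoothly by zero to $t\ge0$.

It remains to check the stated asymptotics. For $\rho\le\frac12$ we have $h=\lambda+\eta$ with $\eta\in X^1$, so $h/\lambda\to1$. Each $x$ derivative costs $\lambda^{-1/2}$. Therefore
$$\|h-h_*\|_{C^3}+\|u\|_\infty\le L^C\delta^{1/2}\to0.$$
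On the axis, $u_3$ goes from $0$ to $h_t$ across the gap. Hence
$$\|\nabla u\|_\infty\ge\frac{|h_t(t,0)|}{h(t,0)}=(1+o(1))\,t^{-2}.$$
Translating time by $T$ completes the proof. ∎
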